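\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Low-rank modules over one-relator group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=F/\ncl{w}$ be a torsion-free one-relator group, and let $\pi(w)$ be
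the primitivity rank of $w\neq1$. Louder and Wilton showed that subgroups
of $G$ with fewer than $\pi(w)$ generators are free. We prove the same
statement for modules. Over any field $k$, a submodule of a free
$k[G]$-module with fewer than $\pi(w)$ generators is free, and a non-free
one with $\pi(w)$ generators is induced from one of finitely many
one-relator subgroups. Thus $k[G]$ is an $n$-fir exactly when $n<\pi(w)$,
and the presentation complex of $G$ has negative immersions exactly when
$k[G]$ is a $2$-fir.

These results follow from an induction theorem, valid for a large class of
locally indicable groups, which compares the dimension of a module with
the first $L^2$-Betti numbers of subgroups.
\end{abstract}

\section{Introduction}

\subsection{One-relator groups and their group algebras}

The Nielsen--Schreier theorem has a ring-theoretic strengthening: if $F$ is
a free group and $k$ is a field, then every left ideal of $k[F]$ is a free
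module \cite{cohn,lewin}. Beginning with Magnus' Freiheitssatz, much of the
theory of one-relator groups has been concerned with how much freeness
survives when a single relation is imposed. For subgroups with few
generators there is a complete answer, in terms of an invariant introduced
by Puder \cite{puder}. The purpose of this paper is to give the answer for
modules.

\begin{definition}
Let $F$ be a finitely generated free group. The \emph{primitivity rank}
$\pi(w)$ of $w\in F$ is the least rank of a subgroup $K\leq F$ that
contains $w$ but has no basis containing $w$; it is $\infty$ if there is no
such $K$. Among the subgroups that realize this least rank, those maximal
under inclusion are the \emph{$w$-subgroups} of $F$.
\end{definition}

The condition $\pi(w)>1$ says that $w$ is neither trivial nor a proper
power, so that $G=F/\ncl{w}$ is torsion-free. There are finitely many
$w$-subgroups $K_i$, and each one-relator group $P_i=K_i/\ncl{w}$ embeds in
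$G$ \cite[Lemma 6.4 and Theorem 6.17]{LW}. The $P_i$ are not free.

\begin{thm}[Louder--Wilton {\cite[Theorem 1.5]{LW}}]
Suppose that $\pi(w)>1$. A subgroup of $G=F/\ncl{w}$ of rank less than
$\pi(w)$ is free, and a non-free subgroup of rank $\pi(w)$ is conjugate
into some $P_i$.
\end{thm}

Throughout, $k$ is an arbitrary field and modules are left modules. As for
groups, $\rk(M)$ denotes the least number of generators of a module $M$.
A left ideal $L$ of $k[G]$ is \emph{induced from} a subgroup $H$ if it is
generated by $L_H=L\cap k[H]$; in that case
$L\cong k[G]\otimes_{k[H]}L_H$. Here is our main result.

\begin{theorem}[Low-rank modules over one-relator groups]\label{thm: main}
Let $G=F/\ncl{w}$ with $\pi(w)>1$, and let $M$ be a finitely generated
submodule of a free $k[G]$-module.
\begin{enumerate}[(i)]
\item If $\rk(M)<\pi(w)$ then $M$ is free.
\item If $\rk(M)=\pi(w)$ then $M$ is either free or isomorphic to a left
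  ideal induced from some $P_i$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm: all ranks} below is a version for modules of any rank.

\begin{remark}\label{rem: augmentation}
Let $H$ be a subgroup of a torsion-free group $G$, with augmentation ideal
$I_H\subseteq k[H]$. The left ideal $k[G]I_H$ is generated by $\rk(H)$
elements, and has $I_H$ as a direct summand over $k[H]$. If $k[G]I_H$ is
projective, then $H$ has cohomological dimension at most one over $k$, and
so is free by Dunwoody's form of the Stallings--Swan theorem
\cite{dunwoody}. The freeness theorem of Louder and Wilton is therefore the
case $M=k[G]I_H$ of item (i). Taking $H=P_i$ shows that the bound in (i) is
optimal, for every imprimitive $w$ and every $k$.
\end{remark}

Following Cohn \cite{cohn-book}, a ring is an \emph{$n$-fir} if its left
ideals with at most $n$ generators are free, of unique rank. Uniqueness of
rank is automatic for group algebras. The presentation complex of $G$ has
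negative immersions if and only if $\pi(w)>2$ \cite[Theorem 1.3]{LW}, so
Theorem \ref{thm: main} and Remark \ref{rem: augmentation} show that this
property, and indeed the number $\pi(w)$, can be read off from the ring
$k[G]$.

\begin{corollary}\label{cor: fir}
Let $G=F/\ncl{w}$ with $\pi(w)>1$. Then $k[G]$ is an $n$-fir if and only if
$n<\pi(w)$. In particular, the presentation complex of $G$ has negative
immersions if and only if $k[G]$ is a $2$-fir.
\end{corollary}

The case $n=1$ says that $k[G]$ is a domain, and is due to Lewin and Lewin
\cite{lewin-lewin}. For larger $n$, the closest earlier results use
hyperbolic geometry to construct a Euclidean algorithm. Avramidi did this
for $n=2$ and surface groups of high genus \cite{avramidi}, and the method
was extended as follows.

\begin{thm}[Avramidi--Delzant \cite{AD}]
If a group $G$ acts on a $1$-hyperbolic space with minimal displacement
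greater than $100\log_2((n+1)!)$, then $k[G]$ is an $n$-fir, and
$GL_n(k[G])$ is generated by elementary and diagonal matrices.
\end{thm}

Corollary \ref{cor: fir} needs no metric hypothesis, and gives the exact
range of $n$ for each group. In other directions, Jaikin-Zapirain and
Linton proved that $k[G]$ is coherent in characteristic zero \cite{JL}, and
Shomroni proved an analogue of the $w$-cycles theorem for modules over
$k[F]$ \cite{shomroni}.

\begin{example}
The word $w=acaba^{-1}b^{-1}c^{-1}$ has $\pi(w)=3$ \cite[Example 1.4]{LW},
so the group algebras of $\langle a,b,c\mid w\rangle$ are $2$-firs but not
$3$-firs. A generic word in a free group of rank $n\geq2$ has primitivity
rank $n$ \cite[Corollary 8.3]{puder-expansion}, so the group algebras of a
generic $n$-generator one-relator group are $(n-1)$-firs but not $n$-firs.
\end{example}

The proof also applies to modules whose number of generators is not known
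in advance.

\begin{corollary}\label{cor: stably free}
Let $G=F/\ncl{w}$ with $\pi(w)>1$. If $M\oplus k[G]^a\cong k[G]^{a+r}$ and
$r<\pi(w)-1$, then $M\cong k[G]^r$.
\end{corollary}

Our argument finds a basis without producing a Euclidean algorithm, and we
have not been able to prove the analogue of the second conclusion of
Avramidi and Delzant.

\begin{question}
Is $GL_n(k[G])$ generated by elementary and diagonal matrices whenever
$n<\pi(w)$? Does Corollary \ref{cor: stably free} hold over $\ZZ[G]$?
\end{question}

\subsection{The induction theorem}

The step from subgroups to modules does not depend on having one relator.
Recall that a group is \emph{locally indicable} if each of its non-trivial
finitely generated subgroups maps onto $\ZZ$. For a $k[G]$-module $B$, let
$k(B)$ be the field of fractions of the symmetric algebra of $B$ over $k$.
The group $G$ acts on this field, so we may form the skew group ring
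$k(B)*G$.

\begin{definition}
A locally indicable group $G$ is \emph{admissible} (over $k$) if $k(B)*G$
embeds in a division ring for every $k[G]$-module $B$.
\end{definition}

Bi-orderable groups are admissible by the Mal'cev--Neumann construction,
and locally indicable virtually compact special groups are admissible by
\cite[Theorem 1.3]{FSP}. So are all torsion-free one-relator groups
(Proposition \ref{prop: admissible}).

If $G$ is admissible then $k[G]$ has a canonical division ring of fractions
$\DD_{k[G]}$, its Hughes-free division ring; see Section \ref{sec: rings}.
For a subgroup $H\leq G$ and a $k[H]$-module $M$, put
\[
 \dim M=\dim_{\DD_{k[G]}}\bigl(\DD_{k[G]}\otimes_{k[H]}M\bigr),
 \qquad \delta(H)=\dim I_H\,.
\]
If $k\subseteq\mathbb{C}$ and $H\neq1$ is finitely generated, then
$\delta(H)=b_1^{(2)}(H)+1$, by \cite{JLA}. We will not need this
interpretation.

\begin{theorem}[Induction theorem]\label{thm: induction}
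Let $G$ be admissible, and let $M$ be a finitely generated $k[G]$-module
that admits a non-zero homomorphism to $k[G]$. Then $M$ maps onto a
non-zero left ideal $L$ which is induced from a finitely generated subgroup
$H$ with
\[
 \delta(H)\leq\dim L\leq\dim M\,.
\]
\end{theorem}

Consequently, non-free modules first appear in exactly the same dimension
as non-free subgroups.

\begin{corollary}\label{cor: threshold}
For an admissible group $G$ and an integer $r\geq0$, the following are
equivalent.
\begin{enumerate}[(i)]
\item Every finitely generated subgroup $H\leq G$ with $\delta(H)\leq r$ is
  free.
\item Every finitely generated submodule $M$ of a free $k[G]$-module with
  $\dim M\leq r$ is free.
\end{enumerate}
\end{corollary}

Theorem \ref{thm: main} is obtained by combining the induction theorem with
the one-relator pushout inequality of \cite{LW}. In particular, we do not
give an independent proof of the theorem of Louder and Wilton.

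\subsection{Remarks about the proof of Theorem \ref{thm: induction}}

Fix generators of $M$, and choose a non-zero homomorphism $M\to k[G]$ for
which their images have the smallest total support. Let $L$ be the image.
Over the field $k(k[G]/L)$, each element of $L$ can be viewed as a finitely
supported measure of total mass zero. If the subgroup $H$ that supports $L$
has $\delta(H)>\dim L$, a dimension count gives a non-zero cocycle on $H$
against which all these measures have zero first moment. The lowest
non-vanishing moment is then a homomorphism from $L$ to a tensor power of a
division ring, and it sends an element with $s$ terms to a tensor of rank
less than $s$. Finally, the \emph{tower lemma} of \S\ref{ss: tower}
converts tensors of small rank back into elements of $k[G]$ with small
support, contradicting minimality.

Several of these ideas have precedents. Minimizing supports is reminiscent
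of the minimal cuts in proofs of Stallings' theorem on ends. Repeated
passage to kernels of maps onto $\ZZ$ is the method of Higman \cite{higman}
and of Howie's towers \cite{howie}. Dimensions of spaces of cocycles were
used to control subgroups by Peterson and Thom \cite{PT} and, with division
ring coefficients, by Jaikin-Zapirain \cite{jaikin}.

\section{Division rings and dimension}\label{sec: rings}

\subsection{Hughes-free division rings}

Let $G$ be a locally indicable group acting by $k$-automorphisms on a field
$E\supseteq k$. The skew group ring $E*G$ has $E$-basis $G$, and its
multiplication is determined by $g\lambda=g(\lambda)g$ for $\lambda\in E$.
If $\DD$ is a division ring containing $E*G$ and $H\leq G$, we write
$\DD_H$ for the division subring generated by $E*H$.

\begin{definition}
The division ring $\DD$ is \emph{Hughes-free} for $E*G$ if $\DD=\DD_G$ and
the following holds. Whenever $H\leq G$ is finitely generated,
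$\phi\colon H\to\ZZ$ is a homomorphism with kernel $N$, and $\phi(t)=1$,
the powers of $t$ are left linearly independent over $\DD_N$.
\end{definition}

In this case $\DD_H$ is Hughes-free for $E*H$, for every $H\leq G$. Hughes
proved that any two Hughes-free division rings for $E*G$ are isomorphic, by
an isomorphism that is the identity on $E*G$ \cite{hughes}.

The rest of this subsection supplies the existence statements that we need,
for which we claim no novelty; see \cite{FSP,FGSP} for more on such
embeddings. The first is an adaptation of Dedekind's argument for the
independence of characters.

\begin{lemma}\label{lem: Hughes}
If $G$ is admissible and $B$ is a $k[G]$-module, then $k(B)*G$ has a
Hughes-free division ring.
\end{lemma}

\begin{proof}
Let $B'=B\oplus\bigoplus_{N\leq G}k[G/N]$, and write $y_{gN}\in k(B')$ for
the basis vector corresponding to the coset $gN$. Embed $k(B')*G$ in a
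division ring, and let $\DD$ be the division subring generated by $k(B)*G$.
Take $N$ and $t$ as in the definition, and suppose that $\sum_i d_it^i=0$
with $d_i\in\DD_N$. The element $y_N$ commutes with $k(B)*N$, hence with
$\DD_N$, and $y_Nt^i=t^iy_{t^{-i}N}$. Multiplying on the left by $y_N^j$
gives
\[
 \sum_i d_it^i\,(y_{t^{-i}N})^j=0\qquad\text{for all }j\geq0\,.
\]
The $y_{t^{-i}N}$ are distinct elements of the field $k(B')$, so their
Vandermonde matrix is invertible. Hence every $d_it^i$ is zero.
\end{proof}

We combine this with a theorem of Fisher and S\'anchez-Peralta.

\begin{thm}[{\cite[Theorem 1.4]{FSP}}]
Let $C$ be the fundamental group of a graph of groups, and let $E*C$ be a
crossed product of $C$ with a division ring. If each vertex group $C_v$ is
locally indicable and $E*C_v$ has a Hughes-free division ring, then $E*C$
embeds in a division ring.
\end{thm}

\begin{proposition}\label{prop: admissible}
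Every torsion-free one-relator group $G$ is admissible.
\end{proposition}

\begin{proof}
By Brodski\u{\i}'s theorem, $G$ is locally indicable \cite{brodskii}. Free
groups are bi-orderable, hence admissible. If $G$ is not free, then by the
Magnus--Moldavanski\u{\i} method \cite[\S IV.5]{LS} it embeds in an HNN
extension $C$ of a torsion-free one-relator group $G'$ with a shorter
relator. By induction, $G'$ is admissible. Given a $k[G]$-module $B$, put
$B'=k[C]\otimes_{k[G]}B$. Lemma \ref{lem: Hughes} provides a Hughes-free
division ring for $k(B')*G'$, so $k(B')*C$ embeds in a division ring. So
does its subring $k(B)*G$.
\end{proof}

\subsection{Dimension}\label{ss: dimension}

Let $G$ be admissible. The case $B=0$ of Lemma \ref{lem: Hughes} gives the
division ring $\DD_{k[G]}$ of the introduction. If $\DD$ is Hughes-free for
some $k(B)*G$, then the division subring of $\DD$ generated by $k[G]$ is
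Hughes-free for $k[G]$, and so is a copy of $\DD_{k[G]}$. Dimensions may
therefore be computed using $\DD$. In particular, for a finitely generated
$k[H]$-module $M$, the right $\DD$-vector space $\Hom_{k[H]}(M,\DD)$ has
dimension $\dim M$. For finitely generated $H$, the case $M=I_H$ shows that
$\delta(H)$ is the dimension of the right $\DD$-vector space of cocycles
\[
 Z^1(H;\DD)=\{\xi\colon H\to\DD\mid \xi(gh)=\xi(g)+g\xi(h)\}\,.
\]

Dimension is additive on direct sums, is unchanged by induction from a
subgroup, and does not increase on passing to a quotient.

\begin{lemma}\label{lem: dimension}
Let $M$ be a finitely generated $k[G]$-module.
\begin{enumerate}[(i)]
\item If $M$ is not free then $\dim M\leq\rk(M)-1$.
\item If $M$ is a submodule of a free module, then any surjection $M\to L$
  with $\dim L=\dim M$ is an isomorphism. In particular, $\dim M=0$ only if
  $M=0$.
\end{enumerate}
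\end{lemma}

\begin{proof}
A generating set of size $\rk(M)$ spans $\DD\otimes_{k[G]}M$, and a
non-trivial relation among its members remains non-trivial over $\DD$. This
gives (i). In (ii), the map $M\to\DD\otimes_{k[G]}M$ is injective, because
the corresponding map for a free module is. The map
$\DD\otimes_{k[G]}M\to\DD\otimes_{k[G]}L$ is an isomorphism, and the
composite factors through $L$.
\end{proof}

\section{Proof of the induction theorem}

For $b=\sum_g b_gg\in k[G]$, we write $|b|$ for the cardinality of its
support.

\subsection{The tower lemma}\label{ss: tower}

Let $G$ be locally indicable, acting on $E\supseteq k$ as before, and let
$\DD$ be Hughes-free for $E*G$. An $E*G$-module is an $E$-vector space with
a semilinear action of $G$. Unadorned tensor products are over $E$, and
carry the diagonal action.

Let $V$ and $V'$ be left $\DD$-vector spaces, let $U$ be any $E*G$-module,
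and put
\[
 T=V\otimes V'\otimes U\,.
\]
The \emph{tensor rank} $\rho(m)$ of $m\in T$ is the least number of terms
in an expression $m=\sum_l x_l\otimes z_l$ with $x_l\in V$ and
$z_l\in V'\otimes U$. Equivalently, it is the rank of the matrix of $m$ in
$E$-bases of $V$ and $V'\otimes U$. It is subadditive and $G$-invariant.

\begin{lemma}[Tower lemma]\label{lem: tower}
Let $(a_{ji})$ be a finite matrix over $k[G]$. Suppose that
$m_1,\dots,m_n\in T$ are not all zero and satisfy
\begin{equation}\label{eq: system}
 \sum_i a_{ji}m_i=0\qquad\text{for all }j\,.
\end{equation}
Then there are $b_1,\dots,b_n\in k[G]$, not all zero, such that
$\sum_i a_{ji}b_i=0$ for all $j$ and $|b_i|\leq\rho(m_i)$ for all $i$.
\end{lemma}

\begin{proof}
We discard each unknown with $m_i=0$, setting $b_i=0$, and then each
equation whose coefficients all vanish. Let $\ell_j=\sum_i|a_{ji}|\geq1$ be
the number of terms in the $j$th equation. The \emph{complexity} is the
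pair
\[
 \Bigl(\ \sum_i\bigl(2\rho(m_i)-1\bigr),\ \sum_j(2\ell_j-1)\Bigr)\,,
\]
ordered lexicographically. We argue by induction on complexity, for all
choices of $G$, $\DD$, $V$, $V'$ and $U$ at once.

Let $\Gamma$ be the bipartite graph whose vertices are the equations and
the unknowns, with an edge labelled $g$ joining $j$ to $i$ for each
$g\in\supp(a_{ji})$. For $f_j,g_i\in G$, we may replace $a_{ji}$ by
$f_ja_{ji}g_i^{-1}$ and $m_i$ by $g_im_i$ without affecting the complexity
or the conclusion. We may therefore assume that all edges of some maximal
forest in $\Gamma$ are labelled $1$. Let $H$ be the subgroup generated by
the labels.

If $H=1$ then all the $a_{ji}$ lie in $k$. Choose a $k$-linear map
$\lambda\colon T\to k$ with $\lambda(m_1)\neq0$, and take
$b_i=\lambda(m_i)\in k\subseteq k[G]$.

Otherwise, choose a surjection $\phi\colon H\to\ZZ$, with kernel $N$, and
an element $t$ with $\phi(t)=1$. We will construct a system of smaller
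complexity over $N$.

\medskip\noindent\emph{Expanding in opposite directions.}
Since $\DD$ is Hughes-free, the subring $\bigoplus_p\DD_Nt^p$ is a skew
Laurent polynomial ring over $\DD_N$. This is an Ore domain, and $\DD_H$ is
its division ring of fractions. Hence $\DD_H$ embeds in both of the skew
Laurent series rings $\DD_N((t))$ and $\DD_N((t^{-1}))$.

Choose $\DD_H$-bases of $V$ and $V'$. Let $V_p\subseteq V$ and
$V'_p\subseteq V'$ be the $\DD_N$-subspaces of vectors all of whose
coordinates lie in $\DD_Nt^p$. Expand the coordinates of $x\in V$ in
$\DD_N((t))$, and those of $x'\in V'$ in $\DD_N((t^{-1}))$. This defines
$E$-linear coefficient maps $x\mapsto x_p\in V_p$ and
$x'\mapsto x'_q\in V'_q$, where $x_p=0$ for $p\ll0$ and $x'_q=0$ for
$q\gg0$. Tensoring, we obtain maps
\[
 T\to V_p\otimes V'_q\otimes U\,,\qquad m\mapsto m[p,q]\,.
\]
A vector of $V$ or $V'$ is determined by its coefficients, and since $E$ is
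a field the same holds in $T$. Moreover, for $h\in H$,
\begin{equation}\label{eq: shift}
 (hm)[p+\phi(h),q+\phi(h)]=h\cdot m[p,q]\,.
\end{equation}

There are $p_0$ and $q_0$ such that every non-zero $m_i[p,q]$ has
$p\geq p_0$ and $q\leq q_0$. So there is a largest value $s$ of $q-p$ for
which some $m_i[p,q]$ is non-zero. Put
\[
 m_{i,p}=t^{-p}\cdot m_i[p,p+s]\in V_0\otimes V'_s\otimes U\,.
\]
These tensors are not all zero, and they vanish unless
$p_0\leq p\leq q_0-s$. With $p$ and $p'$ ranging over this interval, the
block matrix $(m_i[p,p'+s])_{p,p'}$ is the image of $m_i$ under the tensor
product of two linear maps,
\[
 V\to\bigoplus_pV_p\qquad\text{and}\qquad
 V'\otimes U\to\bigoplus_{p'}V'_{p'+s}\otimes U\,,
\]
so it has rank at most $\rho(m_i)$. By the choice of $s$, its blocks with
$p'>p$ vanish. The rank of a block triangular matrix is at least the sum of
the ranks of its diagonal blocks, so
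\begin{equation}\label{eq: rank}
 \sum_p\rho(m_{i,p})\leq\rho(m_i)\,.
\end{equation}

\medskip\noindent\emph{The system over $N$.}
Let $a_{ji}^{(d)}$ be the part of $a_{ji}$ supported on $\phi^{-1}(d)$.
Taking the $[r,r+s]$ coefficient of \eqref{eq: system} and using
\eqref{eq: shift}, we find that
\begin{equation}\label{eq: new}
 \sum_{i,p}\bigl(t^{-r}a_{ji}^{(r-p)}t^p\bigr)\,m_{i,p}=0
 \qquad\text{for all }j\text{ and }r\,.
\end{equation}
The coefficients lie in $k[N]$. After discarding zero unknowns and empty
equations, this is a finite system as in the statement, for the data $N$,
$\DD_N$, $V_0$, $V'_s$ and $U$.

We claim that its complexity is smaller. By \eqref{eq: rank}, the first
coordinate does not increase, and it decreases unless for each $i$ there is
exactly one $p=p(i)$ with $m_{i,p}\neq0$. Suppose that this is so. The
$\ell_j$ terms of the $j$th old equation are then shared out among the new
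equations $(j,r)$: the term $g$ of $a_{ji}$ goes to $r=\phi(g)+p(i)$. The
second coordinate therefore decreases, unless for each $j$ all the terms go
to a single $r=r(j)$. In that event $\phi(g)=r(j)-p(i)$ for every edge
labelled $g$ from $j$ to $i$. Since the maximal forest is labelled $1$, the
function on the vertices of $\Gamma$ given by $r(\cdot)$ and $p(\cdot)$ is
constant on components. So $\phi$ kills every label, contradicting its
surjectivity. This proves the claim.

By induction, \eqref{eq: new} has a non-zero solution $b_{i,p}\in k[N]$
with $|b_{i,p}|\leq\rho(m_{i,p})$. Put $b_i=\sum_pt^pb_{i,p}$. The summands
have disjoint supports, so the $b_i$ are not all zero, and
$|b_i|\leq\rho(m_i)$ by \eqref{eq: rank}. Finally,
\[
 \sum_ia_{ji}b_i
 =\sum_rt^r\sum_{i,p}\bigl(t^{-r}a_{ji}^{(r-p)}t^p\bigr)b_{i,p}=0\,.\qedhere
\]
\end{proof}

We will use the lemma in the following form.

\begin{corollary}\label{cor: tower}
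Let $M$ be a $k[G]$-module generated by $e_1,\dots,e_n$, and let
$\mu\colon M\to T$ be a non-zero homomorphism. Then there is a non-zero
homomorphism $\beta\colon M\to k[G]$ with $|\beta(e_i)|\leq\rho(\mu(e_i))$
for all $i$.
\end{corollary}

\begin{proof}
The relations among the $e_i$ are row vectors in
$k[G]^n\subseteq\DD^n$. Choose finitely many of them with the same left
$\DD$-span as all of them, and apply Lemma \ref{lem: tower} to these, with
$m_i=\mu(e_i)$. The resulting $b_i$ satisfy every relation, so
$e_i\mapsto b_i$ defines $\beta$.
\end{proof}

\subsection{Moments}

Now let $G$ be admissible, and let $L$ be a non-zero finitely generated
left ideal of $k[G]$. We associate to $L$ a subgroup and a field.

Call a non-zero element of $L$ \emph{minimal} if its support does not
properly contain the support of another non-zero element of $L$. By
induction on the size of the support, every element of $L$ is a sum of
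minimal ones. So $L$ has a finite generating set $\mathcal{C}$ of minimal
elements, and after translating we may assume that $1\in\supp(c)$ for each
$c\in\mathcal{C}$. Let $H$ be the subgroup generated by these supports.
Then $H$ is finitely generated, $L$ is induced from $H$, and
$L_H=L\cap k[H]$ is generated over $k[H]$ by $\mathcal{C}$.

Let $B=k[G]/L$ and $E=k(B)$, and let $v\in B\subseteq E$ be the image of
$1$. For $b\in k[G]$,
\begin{equation}\label{eq: mass}
 b\in L\quad\Longleftrightarrow\quad\sum_gb_g\,g(v)=0\ \text{ in }E\,.
\end{equation}
Let $\DD$ be Hughes-free for $E*G$.

\begin{definition}
For $\xi\in Z^1(H;\DD)$ and $j\geq0$, the \emph{$j$th moment} of
$b\in L_H$ is
\[
 \mu_j(b)=\sum_{h\in H}b_h\,h(v)\,\xi(h)^{\otimes j}\in\DD^{\otimes j}\,.
\]
Here each factor $\DD$ is an $E*G$-module by left multiplication, and
$\DD^{\otimes0}=E$.
\end{definition}

By \eqref{eq: mass}, $\mu_0=0$. As for ordinary measures, the lowest
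non-vanishing moment does not depend on the choice of origin.

\begin{lemma}\label{lem: moments}
Let $j\geq1$, and suppose that $\mu_0,\dots,\mu_{j-1}$ vanish on $L_H$.
Then $\mu_j$ is a homomorphism of $k[H]$-modules, and for $b\neq0$ the
tensor $\mu_j(b)$ is a sum of at most $|b|-1$ pure tensors.
\end{lemma}

\begin{proof}
For every $x\in\DD$ we have
\begin{equation}\label{eq: origin}
 \mu_j(b)=\sum_hb_h\,h(v)\,(\xi(h)-x)^{\otimes j}\,.
\end{equation}
Indeed, on expanding the right-hand side, each term other than $\mu_j(b)$
is obtained from a lower moment of $b$ by inserting factors $-x$. Taking
$x=\xi(h_0)$ with $h_0\in\supp(b)$ gives the bound on the number of pure
tensors. For $g\in H$, the cocycle identity gives
$\xi(gh)=g\,(\xi(h)-\xi(g^{-1}))$, so
\[
 \mu_j(gb)=\sum_hb_h\,(gh)(v)\,\xi(gh)^{\otimes j}
 =g\cdot\sum_hb_h\,h(v)\,\bigl(\xi(h)-\xi(g^{-1})\bigr)^{\otimes j}\,,
\]
which is $g\cdot\mu_j(b)$ by \eqref{eq: origin}.
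\end{proof}

\begin{lemma}\label{lem: nonvanishing}
If $\xi\neq0$ then some $\mu_j$ is non-zero on $L_H$.
\end{lemma}

\begin{proof}
Suppose that all moments vanish, and let $c\in\mathcal{C}$. For $E$-linear
functionals $\lambda_1,\dots,\lambda_j\colon\DD\to E$, applying
$\lambda_1\otimes\dots\otimes\lambda_j$ to $\mu_j(c)$ shows that
\[
 \sum_hc_h\,h(v)\,Q(\xi(h))=0
\]
when $Q$ is the pointwise product $\lambda_1\cdots\lambda_j$. The same
therefore holds when $Q$ is any polynomial in such functionals. For each
$h\in\supp(c)$ with $\xi(h)\neq0$, choose $\lambda_h$ with
$\lambda_h(\xi(h))=1$, and take $Q=\prod_h(1-\lambda_h)$. We obtain
$\sum_{\xi(h)=0}c_h\,h(v)=0$. By \eqref{eq: mass}, the element
$\sum_{\xi(h)=0}c_hh$ lies in $L$. It is non-zero, because $1\in\supp(c)$
and $\xi(1)=0$. Since $c$ is minimal, $\xi$ vanishes on $\supp(c)$. These
supports generate $H$, so $\xi=0$.
\end{proof}

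\begin{proposition}\label{prop: descent}
Suppose that $\delta(H)>\dim L$, and let $b_1,\dots,b_n$ be any non-zero
elements that generate $L$. Then there is a non-zero homomorphism
$\beta\colon L\to k[G]$ with $|\beta(b_i)|<|b_i|$ for all $i$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: moments} with $j=1$, the assignment $\xi\mapsto\mu_1$
defines a map
\[
 Z^1(H;\DD)\to\Hom_{k[H]}(L_H,\DD)\,,
\]
which is right $\DD$-linear. By \S\ref{ss: dimension}, the source has
dimension $\delta(H)$ and the target has dimension $\dim L_H=\dim L$. So we
may fix $\xi\neq0$ with $\mu_1=0$. By Lemma \ref{lem: nonvanishing} there
is a least $j$ with $\mu_j\neq0$, and $j\geq2$. By Lemma
\ref{lem: moments}, $\mu_j$ extends to a non-zero homomorphism of
$k[G]$-modules
\[
 \mu\colon L\cong k[G]\otimes_{k[H]}L_H\longrightarrow
 T=\DD\otimes\DD\otimes\DD^{\otimes(j-2)}\,.
\]
Write a non-zero $b\in L$ as $\sum_lg_lc_l$, with the $g_l$ in distinct
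left cosets of $H$ and $0\neq c_l\in L_H$. By Lemma \ref{lem: moments}
again,
\[
 \rho(\mu(b))\leq\sum_l\rho(\mu_j(c_l))\leq\sum_l(|c_l|-1)<|b|\,.
\]
Corollary \ref{cor: tower} now provides $\beta$.
\end{proof}

\subsection{Minimal supports and the proof of Theorem \ref{thm: induction}}

\begin{proof}[Proof of Theorem \ref{thm: induction}]
Fix generators $e_1,\dots,e_n$ of $M$, and choose a non-zero homomorphism
$\alpha\colon M\to k[G]$ that minimizes $\sum_i|\alpha(e_i)|$. Its image
$L$ has $\dim L\leq\dim M$, and is induced from the finitely generated
subgroup $H$ constructed above. Suppose that $\delta(H)>\dim L$, and apply
Proposition \ref{prop: descent} to those $\alpha(e_i)$ that are non-zero.
Then $\beta\circ\alpha$ is non-zero and has smaller total support than
$\alpha$, a contradiction.
\end{proof}

\begin{remark}\label{rem: summand}
If the subgroup $H$ in Theorem \ref{thm: induction} is free, then $L_H$ is
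a free $k[H]$-module \cite{cohn,lewin}, so $L$ is a non-zero free
$k[G]$-module. Hence $M$ maps onto $k[G]$, and $M\cong k[G]\oplus M'$ with
$M'$ finitely generated and $\dim M'=\dim M-1$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor: threshold}]
Assume (i), and let $M\neq0$ be as in (ii). Some coordinate projection
$M\to k[G]$ is non-zero, so Theorem \ref{thm: induction} applies, and the
subgroup it provides is free. By Remark \ref{rem: summand} and induction on
dimension, $M$ is free. Conversely, $\dim k[G]I_H=\delta(H)$, so (ii)
implies (i) by Remark \ref{rem: augmentation}.
\end{proof}

\section{Modules over one-relator groups}

In this section $G=F/\ncl{w}$ with $\pi(w)>1$, and $X$ is the presentation
complex of $G$. By Proposition \ref{prop: admissible}, $G$ is admissible.

\subsection{Subgroups and one-relator pushouts}

We need the following three facts from \cite{LW}.
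\begin{enumerate}[(a)]
\item Every finitely generated $H\leq G$ is, up to conjugacy, the direct
  limit of a sequence of surjections $\pi_1Y_0\to\pi_1Y_1\to\cdots$ over
  $G$, where each $Y_i$ is a finite connected $2$-complex without free
  faces, immersed in $X$ \cite[Lemma 6.13]{LW}.
\item Let $Y\looparrowright X$ be an immersion of a finite connected
  complex with at least one $2$-cell and no free faces. It factors as
  $Y\looparrowright\hat Y\looparrowright X$, where $\hat Y$, the immersed
  one-relator pushout, is finite and connected, has one $2$-cell, and
  satisfies $\chi(\hat Y)\geq\chi(Y)$ \cite[Corollary 3.2]{LW}.
\item A finite connected complex that immerses in a one-relator complex
  with primitive relator Nielsen reduces to a graph, and so has free
  fundamental group \cite[Lemma 6.9]{LW}.
\end{enumerate}
The next proof follows that of \cite[Lemma 6.16]{LW}, with $\delta(H)$ in
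place of the rank.

\begin{lemma}\label{lem: subgroups}
Let $H\leq G$ be finitely generated and not free. Then $H$ is conjugate
into the image of a subgroup $K\leq F$ which contains $w$ as an imprimitive
element and has $\rk(K)\leq\delta(H)+1$.
\end{lemma}

\begin{proof}
Take $Y_i$ as in (a), and let $\DD=\DD_{k[G]}$. The spaces
$Z^1(\pi_1Y_i;\DD)$ form a descending chain of finite-dimensional right
$\DD$-vector spaces with intersection $Z^1(H;\DD)$, so they have dimension
$\delta(H)$ for all large $i$. The group $\pi_1Y_i$ has a presentation of
deficiency $1-\chi(Y_i)$. A cocycle is specified by its values on the
generators, subject to one linear equation for each relator. Therefore
$\delta(H)\geq1-\chi(Y_i)$ for all large $i$.

If infinitely many $\pi_1Y_i$ were free then their ranks would stabilize,
and since finitely generated free groups are Hopfian, $H$ would be free. So
we may choose $Y=Y_i$ with $\pi_1Y$ not free and
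$\chi(Y)\geq1-\delta(H)$. Take $\hat Y$ as in (b), and let $K\leq F$ be the
fundamental group of its one-skeleton, conjugated so that the $2$-cell is
attached along $w$. Then $H$ is conjugate into the image of $K$, and
\[
 \rk(K)=2-\chi(\hat Y)\leq2-\chi(Y)\leq\delta(H)+1\,.
\]
By (c), $w$ is not primitive in $K$.
\end{proof}

\subsection{Modules and primitivity rank}

We can now prove a statement about modules of every rank.

\begin{theorem}\label{thm: all ranks}
Let $M$ be a non-zero finitely generated submodule of a free $k[G]$-module,
and suppose that $k[G]$ is not a direct summand of $M$. Then $M$ maps onto
a non-zero left ideal $L$ induced from the image of a subgroup $K\leq F$,
where $K$ contains $w$ as an imprimitive element and
\[
 \pi(w)\leq\rk(K)\leq\dim L+1\leq\dim M+1\leq\rk(M)\,.
\]
\end{theorem}

\begin{proof}
Take $L$ and $H$ from Theorem \ref{thm: induction}. By Remark
\ref{rem: summand}, $H$ is not free. Lemma \ref{lem: subgroups} gives $K$,
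with $\rk(K)\leq\delta(H)+1\leq\dim L+1$, and $g\in G$ such that $g^{-1}Hg$
lies in the image of $K$. The left ideal $Lg\cong L$ is generated by
$g^{-1}L_Hg$, so it is induced from the image of $K$, and we replace $L$ by
it. The first inequality holds by the definition of $\pi(w)$, and the last
by Lemma \ref{lem: dimension}(i).
\end{proof}

\begin{corollary}\label{cor: dimension}
Let $M$ be a finitely generated submodule of a free $k[G]$-module.
\begin{enumerate}[(i)]
\item If $\dim M<\pi(w)-1$ then $M$ is free.
\item If $\dim M=\pi(w)-1$ then $M$ is either free or isomorphic to a left
  ideal induced from some $P_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), Theorem \ref{thm: all ranks} shows that $M$ is zero or has
$k[G]$ as a direct summand, and the result follows by induction on
$\dim M$.

In case (ii), if $M\cong k[G]\oplus M'$ then $M'$ is free by (i), and so is
$M$. Otherwise take $L$ and $K$ from Theorem \ref{thm: all ranks}. The
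inequalities there force $\rk(K)=\pi(w)$ and $\dim L=\dim M$. The first
equality implies that $K$ lies in some $w$-subgroup $K_i$, so $L$ is
induced from $P_i$. The second implies that $M\cong L$, by Lemma
\ref{lem: dimension}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
If $M$ is not free then $\dim M\leq\rk(M)-1$ by Lemma
\ref{lem: dimension}(i). Both assertions now follow from Corollary
\ref{cor: dimension}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: stably free}]
The module $M$ is a finitely generated submodule of a free module and has
dimension $r$, so Corollary \ref{cor: dimension}(i) applies.
\end{proof}

\end{document}
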